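\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\clo}{\mathrm{S}^1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\tDiff}{\widetilde{\mathrm{Diff}}{}}
\newcommand{\Fol}{\mathrm{Fol}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\fol}{\mathrm{fol}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\tR}{\widetilde{\mathcal R}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
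\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}
\newtheorem{qsintro}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Mather invariant, circle actions, and the failure of local connectedness for spaces of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By a theorem of Thurston \cite{thurston}, a closed connected manifold $M$ carries a smooth codimension-one foliation exactly when its Euler characteristic vanishes, and every hyperplane field is then homotopic to an integrable one. Much less is known about how foliations can be deformed into one another. For $1\le r\le\infty$, let $\Fol^r(M)$ be the space of integrable $C^r$ hyperplane fields on $M$, endowed with the $C^r$ topology. The following problem is recalled as a longstanding one by Eynard-Bontemps and Navas in \cite[\S 8]{EN}.

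\begin{qsintro}\label{q:main}
Is the space of codimension-one foliations of a given manifold locally path-connected?
\end{qsintro}

Through holonomy, this is closely tied to the topology of spaces of group actions on 1-manifolds. In the seventies, Rosenberg asked the same question for pairs of commuting circle diffeomorphisms (see \cite{EN2,navas-ICM}). Most of the progress has concerned the global versions of these problems:

\vspace{0.1cm}

\noindent - On a closed 3-manifold, two sufficiently close taut foliations are joined by a path of foliations \cite{larcanche}. The path, however, goes far away from both.

\vspace{0.1cm}

\noindent - On a closed oriented 3-manifold, cooriented smooth foliations that are homotopic as plane fields lie in the same connected component of $\Fol^\infty(M)$ \cite{eynard}.

\vspace{0.1cm}

\noindent - Homotopic taut foliations cannot always be joined through taut foliations \cite{bowden,vogel}.

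\vspace{0.1cm}

\noindent - The space of $\Z^d$ actions on the interval is connected in classes $C^\infty$ \cite{BE} and $C^2$ \cite{EN2}. In class $C^1$, it is path-connected for both the interval and the circle \cite{navas-C1}.

\vspace{0.1cm}

The goal of this work is to show that the answer to Question \ref{q:main} is negative for \emph{every} closed foliated manifold of dimension at least 4, and inside every deformation class.

\begin{thmintro}\label{t:main}
Let $M$ be a closed manifold of dimension $n\ge4$, and let $\cF_0\in\Fol^\infty(M)$. There exist a Cantor set $K$ in the path component of $\cF_0$ in $\Fol^\infty(M)$ and an open subset $\cU$ of $\Fol^2(M)$ containing $K$ such that distinct points of $K$ lie in distinct connected components of $\cU$. In particular, for $2\le r\le\infty$, the space $\Fol^r(M)$ is not locally connected at any point of $K$.
\end{thmintro}

Thus any two foliations in $K$ are joined by a path of smooth foliations, but every such path leaves the fixed open set $\cU$, however close its endpoints are in the $C^\infty$ topology.

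Theorem \ref{t:main} is deduced in \S\ref{s:main} from two results of independent interest. The first one concerns group actions. For a finitely generated group $\Gamma$, write
$$\cR^r(\Gamma):=\mathrm{Hom}\big(\Gamma,\Diff^r_+(\clo)\big),$$
with the topology of $C^r$ convergence on generators. We denote the rotation number by $\rot$. In \S\ref{s:algebraic} and \S\ref{s:group}, we prove:

\begin{thmintro}\label{t:group}
There exist a finitely presented group $\Gamma$, an element $\mathsf t\in\Gamma$, and a conjugacy-invariant, open and closed subset $\cX$ of $\cR^2(\Gamma)$ such that:
\begin{itemize}
\item[(i)] $\rot(\rho(\mathsf t))$ is irrational for every $\rho\in\cX$;
\item[(ii)] every Diophantine number equals $\rot(\rho(\mathsf t))$ for some minimal real-analytic action $\rho\in\cX$.
\end{itemize}
In particular, for $2\le r\le\omega$, the space $\cR^r(\Gamma)$ has a continuum of connected components.
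\end{thmintro}

The mechanism is the following. Some of the relations of $\Gamma$ confine $\rho(\mathsf t)$, up to conjugacy, to a finite-dimensional family of algebraic circle diffeomorphisms. One more relation forces $\rho(\mathsf t)$ to be conjugate to a rotation. An argument from Galois theory shows that no member of the family has finite order, which excludes rational rotation numbers. On the other hand, the linearization theorem of Herman and Yoccoz provides all the Diophantine ones. The idea of using arithmetic Fuchsian groups to force an element of a finitely presented group to act as an irrational rotation is due to Calegari \cite{calegari}.

The foliations that we build for Theorem \ref{t:main} have compact leaves. Suspending the actions above shows that the phenomenon also occurs when all leaves are dense.

\begin{corintro}\label{c:bundle}
For each $n\ge5$, there is a closed $n$-manifold that is a circle bundle and for which the space of $C^r$ foliations transverse to the fibers, $2\le r\le\infty$, has uncountably many connected components containing a minimal foliation.
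\end{corintro}

The second ingredient transfers any space of actions into the space of foliations of any manifold. Let $\tDiff^r_+(\clo)$ be the group of $C^r$ diffeomorphisms of $\R$ that commute with the unit translation. Given generators $\gamma_1,\dots,\gamma_m$ of $\Gamma$, let $\tR^r(\Gamma)$ be the space of $m$-tuples in $\tDiff^r_+(\clo)$ that lift $(\rho(\gamma_1),\dots,\rho(\gamma_m))$ for some $\rho\in\cR^r(\Gamma)$. This is a covering space of $\cR^r(\Gamma)$, so it has the same local topology.

\begin{thmintro}\label{t:univ}
Let $M$ be a closed manifold of dimension $n\ge4$, let $\cF_0\in\Fol^\infty(M)$, and let $\Gamma$ be any finitely presented group. Then $\tR^\infty(\Gamma)$ is a retract of an open subset of $\Fol^\infty(M)$. More precisely, there are an open set $\mathcal V\subset\Fol^2(M)$ and maps
$$\fol:\tR^\infty(\Gamma)\to\mathcal V\cap\Fol^\infty(M),\qquad \hol:\mathcal V\to\tR^2(\Gamma),\qquad \hol\circ\fol=\id,$$
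with the following properties. The map $\fol$ is continuous for the $C^\infty$ topology and takes its values in the path component of $\cF_0$. The map $\hol$ is continuous from $\mathcal V\cap\Fol^r(M)$ to $\tR^r(\Gamma)$ for $r=2,3,\dots,\infty$.
\end{thmintro}

This is proved in \S\ref{s:univ}. The generators are realized as holonomies by the method of Schweitzer \cite{schweitzer} and Larcanch\'e \cite{larcanche}. The difficulty is to make the \emph{relations} persist for all nearby foliations, given that nothing in the topology of $M$ imposes them. The Mather invariant does this for us: as we show in \S\ref{s:mather}, two hyperbolic compact leaves with a nontrivial Mather invariant between them force certain holonomies to remain equal to the identity under perturbation.

Finally, in \S\ref{s:low} we treat the regularities below $C^2$ by a different and more elementary argument. This one also works in dimension 3, and it answers Rosenberg's question in the negative in these classes.

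\begin{thmintro}\label{t:low}
Let $1\le r<2$. The space of pairs of commuting orientation-preserving $C^r$ diffeomorphisms of the circle (or of the interval) is not locally connected. Neither is $\Fol^r(M)$, for any closed connected manifold $M$ of dimension $n\ge3$ with zero Euler characteristic.
\end{thmintro}

Among closed manifolds of dimension $n\ge3$, Theorems \ref{t:main} and \ref{t:low} settle Question \ref{q:main} for all pairs $(n,r)$ with $1\le r\le\infty$, except for $n=3$ and $r\ge2$. Our method does not reach that case (see Remark \ref{r:dim3}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On a family of algebraic circle diffeomorphisms}
\label{s:algebraic}

In this section and the next one, we view $\clo$ as the unit circle of $\C$. By a \emph{M\"obius map} we mean a holomorphic automorphism of the unit disk. We let $\sigma(z):=-z$. A \emph{lift} of a M\"obius map $B$ is either of the two analytic circle diffeomorphisms $\hat B$ satisfying
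$$\hat B(z)^2=B(z^2).$$

\begin{prop}\label{p:order}
Let $A,B$ be M\"obius maps that are not rotations, and let $\hat B$ be a lift of $B$. Then $t:=A\circ\hat B$ has infinite order.
\end{prop}

\begin{proof}
We work in the field of germs of meromorphic functions along $\clo$. This contains the iterates $z_i:=t^i$, $i\in\Z$, and composition with $t$ is a field automorphism that sends $z_i$ to $z_{i+1}$. For $i\le j$, let
$$K_{i,j}:=\C(z_i,\dots,z_j),\qquad K_i:=K_{i,i}.$$
The rational maps $P(z):=B(z^2)$ and $Q(z):=(A^{-1}(z))^2$ have degree 2, and $P(z_i)=Q(z_{i+1})$. Hence the field $L_i:=\C(P(z_i))$ satisfies
\begin{equation}\label{e:deg}
[K_i:L_i]=[K_{i+1}:L_i]=2.
\end{equation}
It follows that $[K_{i,j}:K_l]$ is finite and is the same for all $l$ with $i\le l\le j$. By shifting indices, we see that it only depends on $j-i$. Call it $d_{j-i}$. By \eqref{e:deg}, each ratio $d_{k+1}/d_k$ equals 1 or 2.

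Since $B$ is not a rotation, $P$ has a \emph{simple} zero $w$ in the open unit disk. Thus $P(z_0)$ is not a square in $K_0$. However, it is a square in $K_1$, so $d_1=2$.

Assume that $t$ has finite order. Then the sequence $d_k$ is bounded, and there is a smallest $N\ge1$ such that $d_{N+1}=d_N$. We have $d_k=2^k$ for $k\le N$ and, for all $i$,
$$K_{i,i+N}=K_{i,i+N+1}=K_{i+1,i+N+1}.$$
Denote this common field by $E$.

We claim that $E$ is a Galois extension of each $L_i$. We will use the following consequence of Artin's theorem: if $E$ is Galois over two subfields and has finite degree over their intersection, then it is Galois over this intersection.

Let us first show, by descending induction on $k\in\{0,\dots,N\}$, that $E$ is Galois over $K_{i,i+k}$ for all $i$. For $k\ge N-1$, the degree is at most 2, and there is nothing to prove. For $k\le N-2$, the fields $K_{i-1,i+k}$ and $K_{i,i+k+1}$ are quadratic extensions of $K_{i,i+k}$. They are different, because together they generate an extension of degree $d_{k+2}/d_k=4$. Their intersection is therefore $K_{i,i+k}$, which completes the induction. In particular, $E$ is Galois over each $K_i$. Since $d_1=2$, we have $K_i\ne K_{i+1}$, hence $L_i=K_i\cap K_{i+1}$. This proves the claim.

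Now $E$ is the function field of a compact Riemann surface $S$, and $z_0$ defines a branched covering $S\to\C\mathrm P^1$. Let $\Sigma$ be its finite set of critical values. Since $P(z_0)$ is a square in $E$, we have $w\in\Sigma$.

The nontrivial automorphisms of $K_0$ over $L_0=\C(P(z_0))$ and over $L_{-1}=\C(Q(z_0))$ are given by $\sigma$ and $\sigma':=A\sigma A^{-1}$, respectively. By the claim, both extend to $E$. In other words, $\sigma$ and $\sigma'$ lift to automorphisms of $S$, and so they preserve $\Sigma$. But they are the half-turns of the hyperbolic disk about the distinct points $0$ and $A(0)$. Their product is a hyperbolic isometry, under which $w$ has an infinite orbit. This contradicts the finiteness of $\Sigma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Forcing irrational rotation numbers: a proof of Theorem \ref{t:group}}
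\label{s:group}

We will use two classical results.

\begin{thm}[Matsumoto \cite{matsumoto}, Ghys \cite{ghys}]\label{t:MG}
Let $\Lambda$ be a torsion-free cocompact Fuchsian group. If an action of $\Lambda$ by orientation-preserving $C^2$ circle diffeomorphisms has the same Euler number as the standard action, then it is conjugate to the latter by an orientation-preserving homeomorphism.
\end{thm}

\begin{thm}[Herman \cite{herman}, Yoccoz \cite{yoccoz-dioph}]\label{t:HY}
A real-analytic circle diffeomorphism with Diophantine rotation number is real-analytically conjugate to a rotation.
\end{thm}

We will also repeatedly use the fact that a circle homeomorphism commuting with an irrational rotation is itself a rotation.

\vspace{0.3cm}

\noindent{\bf {\em Two groups commensurated by the same rotation.}} Let $\Lambda_0$ be the group of maps
$$z\mapsto\frac{uz+\sqrt3\,v}{\sqrt3\,\bar vz+\bar u},\qquad u,v\in\Z[i],\quad |u|^2-3|v|^2=1.$$
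It comes from the elements of norm 1 of an order in the quaternion algebra $(-1,3)_\Q$. This is a division algebra, because 3 is not a sum of two rational squares. Hence $\Lambda_0$ is a cocompact Fuchsian group \cite[Chapter 5]{katok}. Fix a torsion-free subgroup $\Lambda$ of finite index, and let $\hat\Lambda$ be the group of all lifts of elements of $\Lambda$. The involution $\sigma$ is central in $\hat\Lambda$, and $\hat\Lambda/\langle\sigma\rangle=\Lambda$. Both groups are finitely presented.

Let $\zeta:=(3+4i)/5$ and $\xi(z):=\zeta z$. Since $\zeta$ is not an algebraic integer, the rotation $\xi$ is irrational. Conjugation by $\xi^k$ replaces $(u,v)$ by $(u,\zeta^kv)$. For $k=1,2$, it therefore sends the congruence subgroup $\{v\in25\,\Z[i]\}$ into $\Lambda_0$. As $\xi$ is a lift of $\xi^2$, it follows that
$$\Lambda':=\Lambda\cap\xi^{-1}\Lambda\xi\qquad\mbox{and}\qquad\hat\Lambda':=\hat\Lambda\cap\xi^{-1}\hat\Lambda\xi$$
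have finite index in $\Lambda$ and $\hat\Lambda$, respectively. In particular, they are finitely generated. For $\gamma$ in $\Lambda'$ (resp. $\hat\Lambda'$), we denote by $\gamma^\xi$ the element $\xi\gamma\xi^{-1}$ of $\Lambda$ (resp. $\hat\Lambda$).

\vspace{0.3cm}

\noindent{\bf {\em The group $\Gamma$ and the set $\cX$.}} Fix a nontrivial element $a\in\Lambda$ and a lift $\hat a\in\hat\Lambda$ of it. In the free product of $\Lambda$, $\hat\Lambda$ and the free group on three letters $\mathsf x,\mathsf r,\mathsf h$, let
$$\mathsf t:=\mathsf r\,a\,\hat a.$$
We define $\Gamma$ as the quotient of this free product by the relations
\begin{align}
\mathsf x\,\gamma\,\mathsf x^{-1}&=\gamma^\xi\qquad\mbox{for }\gamma\in\Lambda'\mbox{ and for }\gamma\in\hat\Lambda',\label{R1}\\
[\mathsf r,\mathsf x]&=1,\label{R2}\\
[\mathsf t,\mathsf h\,\mathsf x\,\mathsf h^{-1}]&=1.\label{R3}
\end{align}
It suffices to impose \eqref{R1} on generators, so $\Gamma$ is finitely presented.

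For $\rho\in\cR^2(\Gamma)$, the map $\rho(\sigma)$ is either the identity or a fixed-point free involution. In the latter case, $\rho|_{\hat\Lambda}$ induces a $C^2$ action $\bar\rho$ of $\Lambda$ on the circle $\clo/\rho(\sigma)$. Let $\cX$ be the set of $\rho$ for which $\rho(\sigma)\ne\id$ and both $\rho|_\Lambda$ and $\bar\rho$ have the Euler number of the standard action of $\Lambda$.

This set is invariant under conjugacy in $\Diff^2_+(\clo)$. It is open and closed because it is defined by continuous functions with discrete values. Indeed, $\rot(\rho(\sigma))$ lies in $\{0,\frac12\}$. The Euler number of $\rho|_\Lambda$ is the translation number of the surface relator evaluated on lifts to $\R$ of the images of standard generators. That of $\bar\rho$ is twice the analogous translation number, computed from preimages in $\hat\Lambda$ of these generators.

\begin{lem}\label{l:rigid}
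Every $\rho\in\cX$ is topologically conjugate to an action for which $\mathsf x$ acts as $\xi$ and $\mathsf t$ acts as $R_1\,a\,R_2\,\hat a\,R_3$, for some rotations $R_1,R_2,R_3$.
\end{lem}

\begin{proof}
By Theorem \ref{t:MG}, both $\rho|_\Lambda$ and $\bar\rho$ are topologically conjugate to the standard action. After conjugating $\rho$, we may hence assume that $\rho|_\Lambda$ is standard. By \eqref{R1}, the map $\xi^{-1}\rho(\mathsf x)$ commutes with $\Lambda'$, so it fixes the attracting fixed point of each nontrivial element of $\Lambda'$. These points are dense, whence $\rho(\mathsf x)=\xi$. By \eqref{R2}, $\rho(\mathsf r)$ is a rotation.

The conjugacy for $\bar\rho$ lifts to a circle homeomorphism $\psi$ such that
\begin{equation}\label{e:psi}
\psi\rho(\gamma)\psi^{-1}\in\{\gamma,\sigma\gamma\}\qquad\mbox{for all }\gamma\in\hat\Lambda.
\end{equation}
In particular, $\psi\rho(\gamma^2)\psi^{-1}=\gamma^2$. By \eqref{R1} again, $c:=\xi^{-1}\psi\xi\psi^{-1}$ commutes with $\gamma^2$ for every $\gamma\in\hat\Lambda'$. If $\gamma\notin\{\id,\sigma\}$, then $\gamma^2$ has exactly two attracting fixed points, and they are antipodal. Such points are dense, so $c(z)=\pm z$ for all $z$. By connectedness, $c$ equals $\id$ or $\sigma$. In both cases, $\psi$ commutes with $\xi^2$, and is hence a rotation. The lemma now follows from \eqref{e:psi} applied to $\hat a$.
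\end{proof}

\begin{proof}[Proof of Theorem \ref{t:group}]
Let $\rho\in\cX$. By Lemma \ref{l:rigid}, $\rho(\mathsf t)$ is conjugate to $A\circ\hat B$, where $A:=R_1aR_2$, and $\hat B:=\hat aR_3$ is a lift of $B:=aR_3^2$. Since $a$ is hyperbolic, neither $A$ nor $B$ is a rotation. By Proposition \ref{p:order}, $\rho(\mathsf t)$ has infinite order. On the other hand, by \eqref{R3}, it commutes with a conjugate of $\xi$, so it is conjugate to a rotation. This proves (i).

Let now $\alpha$ be Diophantine. As $R$ runs over all rotations, $\rot(R\,a\,\hat a)$ takes all values, so we may choose $R$ for which it equals $\alpha$. By Theorem \ref{t:HY}, there is an analytic diffeomorphism $h$ such that $h^{-1}(R\,a\,\hat a)h$ is a rotation. Let $\Lambda$ and $\hat\Lambda$ act in the standard way, and send $\mathsf x,\mathsf r,\mathsf h$ to $\xi,R,h$, respectively. The relations \eqref{R1}, \eqref{R2} and \eqref{R3} hold, and we get an analytic action in $\cX$. It is minimal because $\xi$ is. This proves (ii).

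Finally, a continuous function with irrational values is constant on connected sets. Since $\cX$ is open and closed, the actions associated to different values of $\alpha$ lie in different components of $\cR^2(\Gamma)$, and {\em a fortiori} of $\cR^r(\Gamma)$ for $r\ge2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On the Mather invariant}
\label{s:mather}

From now on, $\clo=\R/\Z$, and $T_\alpha$ denotes the translation by $\alpha$. A $C^2$ diffeomorphism of a compact interval without interior fixed points embeds into two flows, one for each endpoint. Its \emph{Mather invariant} is the change of coordinates between their time parameters, and it is called \emph{trivial} when the two flows coincide. We refer to \cite{yoccoz} and \cite[\S2]{EN} for details.

The next lemma is a local version of two known facts: the invariant varies continuously, and its nontriviality makes the centralizer discrete \cite{yoccoz}. For hyperbolic fixed points the proof is short, so we include it.

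\begin{lem}\label{l:lock}
Let $I$ be a compact interval and $f_0:I\to\R$ an increasing $C^2$ embedding with exactly two fixed points $p_0<q_0$, both interior to $I$. Assume that $Df_0(p_0)>1>Df_0(q_0)$ and that $f_0|_{[p_0,q_0]}$ has a nontrivial Mather invariant. Let $f:I\to\R$ be sufficiently $C^2$ close to $f_0$, with fixed points $p<q$, and let $g:I\to\R$ be sufficiently $C^1$ close to the identity. If $fg=gf$ wherever both sides are defined, then $g$ is the identity near $q$.
\end{lem}

\begin{proof}
The points $g(p),g(q)$ are fixed by $f$ and close to $p,q$, so $g$ fixes $p$ and $q$. Let $\lambda:=Df(p)$ and $\mu:=Df(q)$. On the respective basins of $p$ and $q$, define
$$\kappa_p(x):=\lim_{k\to\infty}\lambda^k\big(f^{-k}(x)-p\big),\qquad\kappa_q(x):=\lim_{k\to\infty}\mu^{-k}\big(f^k(x)-q\big).$$
The derivative of $\mu^{-k}f^k$ at $x$ is $\prod_{j<k}\big(Df(f^j(x))/\mu\big)$. Since $f^j(x)$ tends to $q$ exponentially fast and $Df$ is Lipschitz, this product converges, locally uniformly in $x$ and $f$. Hence $\kappa_q$ is $C^1$, has positive derivative, and its values depend continuously on $f$. The same holds for $\kappa_p$. By commutativity,
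\begin{equation}\label{e:koenigs}
\kappa_p\circ g=Dg(p)\cdot\kappa_p,\qquad\kappa_q\circ g=Dg(q)\cdot\kappa_q.
\end{equation}

The maps $\psi_p:=\log|\kappa_p|/\log\lambda$ and $\psi_q:=\log|\kappa_q|/\log\mu$ are increasing homeomorphisms from $(p,q)$ to $\R$ that conjugate $f$ to $T_1$. Formula \eqref{e:koenigs}, applied to the elements of the two flows of $f$, shows that they are time parameters for these flows. Thus $M_f:=\psi_q\circ\psi_p^{-1}$ represents the Mather invariant. By hypothesis, $\psi_q-\psi_p$ is nonconstant when $f=f_0$. Hence there is $\delta>0$ such that the oscillation of $M_f-\id$ exceeds $\delta$ for all $f$ close to $f_0$.

By \eqref{e:koenigs}, we have $M_f\circ T_\tau=T_{\tau'}\circ M_f$, where
$$\tau:=\frac{\log Dg(p)}{\log\lambda},\qquad\tau':=\frac{\log Dg(q)}{\log\mu}.$$
Since $M_f-\id$ is bounded, $\tau=\tau'$. If $\tau\ne0$, then, as $M_f$ is increasing and commutes with $T_\tau$, the oscillation of $M_f-\id$ is at most $|\tau|$. This is impossible when $g$ is close enough to the identity. Therefore $Dg(q)=1$, and \eqref{e:koenigs} gives the conclusion.
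\end{proof}

\vspace{0.1cm}

\noindent{\bf {\em A model on the annulus.}} Let $\mathbb A:=\clo\times[0,1]$, with coordinates $(\theta,x)$. Choose smooth functions $u,v$ on $[0,1]$ such that:
\begin{itemize}
\item $u=1$ and $v=0$ near both endpoints;
\item $v\ge0$, with $v=1$ on $[\frac15,\frac45]$;
\item $u$ vanishes only at $p_0:=\frac25$ and $q_0:=\frac35$, and these zeros are simple.
\end{itemize}
Let $U(\theta,x):=u(x)-\beta(\theta,x)$, where $\beta\ge0$ is a nonzero smooth function supported in a very small neighborhood of $(\frac12,\frac12)$. We consider the nonsingular form
\begin{equation}\label{e:omega}
\omega:=U(\theta,x)\,d\theta+v(x)\,dx.
\end{equation}
On the band $\frac15\le x\le\frac45$, the leaves of $\ker\omega$ are the solutions of $dx/d\theta=-U$. Their first return map $f_0$ to $\{\theta=0\}$ is defined on a small compact neighborhood $I$ of $[p_0,q_0]$. It differs from the time-1 map of $-u\,\partial_x$, but only inside one fundamental interval of $(p_0,q_0)$. Such a modification of a time-1 map always has a nontrivial Mather invariant \cite[Lemma 2.2]{EN}. Thus $f_0$ satisfies the hypotheses of Lemma \ref{l:lock}.

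Let $N:=\clo\times\mathbb A$, with coordinates $(s,\theta,x)$, and let $\cG_0$ be the foliation of $N$ defined by $\omega$. On the boundary torus $\{x=1\}$, it induces the foliation by the circles $\theta=\mathrm{const}$. The point is that this very degenerate behavior is stable.

\begin{prop}\label{p:lock}
If $\cG$ is a $C^2$ foliation of $N$ sufficiently $C^2$ close to $\cG_0$, then the foliation that it induces on the torus $\{x=1\}$ has the identity as its first return map to $\{s=0\}$.
\end{prop}

\begin{proof}
Using a partition of unity, fix a vector field $\nu$ on $\mathbb A$ with $\omega(\nu)>0$ that equals $\partial_\theta$ near $\partial\mathbb A$ and $\partial_x$ on the band $\frac15\le x\le\frac45$. Let $W$ be the vector field on $N$ of the form $\partial_s+w\nu$ that is tangent to $\cG$. It is tangent to $\partial N$, and $w$ is $C^2$ small. Its time-1 map induces a diffeomorphism $\Phi$ of $\mathbb A=\{s=0\}$ which preserves the 1-dimensional foliation $\mathcal H$ induced there by $\cG$. We must show that $\Phi$ fixes every point of $\{x=1\}$.

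Over the band, let $W'$ be the vector field of the form $\partial_\theta+w'\partial_x$ that is tangent to $\cG$. The bracket $[W,W']$ is both a multiple of $\partial_x$ and tangent to $\cG$, so it vanishes. The time-1 maps of $W'$ and $W$ thus induce commuting maps $f$ and $g=\Phi|_I$ on the interval $I\subset\{s=\theta=0\}$. They are $C^2$ close to $f_0$ and to the identity, respectively. By Lemma \ref{l:lock}, $\Phi$ fixes pointwise a neighborhood $J\subset I$ of the attracting fixed point $q$ of $f$.

Fix $q_1>q_0$ in $I$. The foliation $\mathcal H$ is directed by a vector field close to $v\,\partial_\theta-U\partial_x$, along which $x$ decreases at a definite rate on $\{x\ge q_1\}$. Hence the leaf $L$ issued from a point $z$ of $\{x=1\}$ enters $\{x<q_1\}$, and then spirals towards the closed leaf through $q$. In particular, $L$ meets $J$, so $\Phi(L)=L$. Since $z$ is the only point of $L$ on $\partial\mathbb A$, we conclude that $\Phi(z)=z$.
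\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{From actions to foliations: a proof of Theorem \ref{t:univ}}
\label{s:univ}

On a product $Y\times\clo$, we call \emph{horizontal} the foliation $d\theta=0$, where $\theta$ is the coordinate on $\clo$. A \emph{$k$-plug} is a codimension-one foliation of $\R^k\times\clo$ that is horizontal outside $D^k\times\clo$, where $D^k$ is the closed unit ball.

\begin{lem}\label{l:insert}
Let $M$ be a closed $n$-manifold, $\cF_0\in\Fol^\infty(M)$, and $2\le k\le n-1$. There are an embedding $e:D^k\times\clo\to M$ and a map $\iota$ from $k$-plugs to foliations of $M$ such that:
\begin{itemize}
\item $\iota$ preserves each class $C^r$ and is continuous for the $C^r$ topology;
\item $\iota$ sends the horizontal plug to $\cF_0$;
\item for every plug $\cP$, the map $e$ is transverse to $\iota(\cP)$, and $e^*\iota(\cP)=\cP$ on $D^k\times\clo$.
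\end{itemize}
\end{lem}

\begin{proof}
Since $M$ is closed, $\cF_0$ admits a closed transversal. Running along it twice and perturbing (recall that $n\ge3$), we obtain an embedded one with trivial normal bundle. This has a neighborhood $\R^{n-1}\times\clo$ on which $\cF_0$ is horizontal. If $k=n-1$, we replace $\cF_0$ by $\cP$ there. Otherwise, we choose in $\R^{n-1}$ a tubular neighborhood $\mathrm S^{n-1-k}\times\R^k$ of a round sphere, and on $\mathrm S^{n-1-k}\times\R^k\times\clo$ we replace $\cF_0$ by the pull-back of $\cP$.
\end{proof}

Suppose that a foliation of $D^3\times\clo$ is transverse to the circle fibers over a connected submanifold $Y\subset D^3$. Lifting loops to the leaves in $Y\times\R$ then defines its \emph{holonomy}, a representation of $\pi_1(Y)$ into $\tDiff_+(\clo)$. (We compose loops from right to left.) For integer or infinite $r$, the holonomy along a fixed loop depends continuously on the foliation in the $C^r$ topology.

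To prescribe holonomies, we will use the following result \cite[Corollaire 5.2, p.~127]{herman}; see also \cite[\S1]{eynard}.

\begin{thm}[Herman]\label{t:herman}
Let $\mu$ be the golden ratio. There is a continuous map $F\mapsto(\lambda_F,H_F)$ from $\tDiff^\infty_+(\clo)$ to $\R\times\tDiff^\infty_+(\clo)$ such that $F=T_{\lambda_F}\circ H_F\,T_\mu\,H_F^{-1}$.
\end{thm}

Fix a presentation $\Gamma=\langle\gamma_1,\dots,\gamma_m\mid w_1,\dots,w_l\rangle$. To each $\mathbf F=(F_1,\dots,F_m)\in\tR^\infty(\Gamma)$ we associate a 3-plug in two steps. The first one adapts the construction of \cite{schweitzer,larcanche}.

\vspace{0.3cm}

\noindent{\bf {\em Realizing the generators.}} In the interior of $D^3$, choose disjoint closed balls $B_1,\dots,B_{2m}$. In the interior of each $B_i$, choose a round circle $C_i$ and a closed tubular neighborhood $N_i$ of it, with radial coordinate $x\in[0,1]$. Let
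$$Y:=D^3\setminus\bigcup_i\mathrm{int}(N_i),$$
with a base point on $\partial D^3$. Let $c_i$ be a based loop in $Y$ that links $C_i$ once and avoids the other balls. Choose a closed 1-form $\eta_i$ on $\R^3\setminus C_i$ with $\int_{c_i}\eta_i=1$. Since the complement of a ball is simply connected, we may take $\eta_i$ to vanish outside a compact subset of $\mathrm{int}(B_i)$.

Fix smooth nonnegative functions $u_0,v_0,\chi$ on $[0,1]$ such that:
\begin{itemize}
\item $u_0=1$ and $v_0=0$ near both endpoints;
\item $u_0$ vanishes exactly on $[\frac13,\frac23]$, and $v_0$ is positive there;
\item $\chi=0$ on $[0,\frac25]$ and $\chi=1$ on $[\frac35,1]$.
\end{itemize}
View them as functions on $N_i$, and extend them to $B_i$ by the constants $1,0,1$, respectively. For $\alpha\in\R$, consider on $B_i\times\clo$ the nonsingular form
$$\Omega_{i,\alpha}:=u_0\,(d\theta-\alpha\,\chi\,\eta_i)+v_0\,dx.$$
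Near each point, either it is closed or it can be written as $u_0(x)\,dy+v_0(x)\,dx$ for some function $y$, because $u_0$ vanishes identically where $\chi$ varies. It is hence integrable. It equals $d\theta$ near $\partial B_i\times\clo$.

Given $H\in\tDiff^\infty_+(\clo)$, push the foliation $\ker\Omega_{i,\alpha}$ forward by $\id\times H$. The result is still horizontal near $\partial B_i\times\clo$. Doing this in each $B_i\times\clo$ with parameters $(\alpha_i,H_i)$, and extending horizontally, we obtain a plug. It is transverse to the fibers over $Y$, and its holonomy along $c_i$ is $H_iT_{\alpha_i}H_i^{-1}$. We denote by $\cP_{\mathbf F}$ the plug corresponding to
$$(\alpha_{2i-1},H_{2i-1}):=(\lambda_{F_i},\id),\qquad(\alpha_{2i},H_{2i}):=(\mu,H_{F_i}).$$
By Theorem \ref{t:herman}, it depends continuously on $\mathbf F$, and its holonomy along $\ell_i:=c_{2i-1}c_{2i}$ is $F_i$.

Notice that $\cP_{\mathbf F}$ is joined to the horizontal plug by a path of smooth plugs. Indeed, we can first move each $(\alpha_i,H_i)$ linearly to $(0,\id)$, and then move $\Omega_{i,0}$ linearly to $d\theta$.

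\vspace{0.3cm}

\noindent{\bf {\em Locking the relations.}} Since $Y$ has dimension 3, the loops $w_j(\ell_1,\dots,\ell_m)$ are freely homotopic in $Y$ to disjoint embedded circles in $\mathrm{int}(Y)$ that avoid the loops $\ell_i$. Choose disjoint tubular neighborhoods $V_1,\dots,V_l\subset\mathrm{int}(Y)$ of these circles, also avoiding the $\ell_i$. Identify each $V_j$ with $\clo\times\{y\in\R^2:|y|\le2\}$, and let $x:=|y|-1$ on it. Let $\mathcal L$ be the foliation of $V_j\times\clo$ defined by the form $\omega$ of \eqref{e:omega} on $\{0\le x\le1\}$ and by $d\theta$ on $\{x\le0\}$. It is smooth, and horizontal near the boundary.

The holonomy of $\cP_{\mathbf F}$ along the core of $V_j$ is conjugate to $w_j(F_1,\dots,F_m)$, so it induces the identity on the circle. Hence there is a unique diffeomorphism $\Theta_{j,\mathbf F}$ of $V_j\times\clo$ that preserves each fiber, is the identity over a chosen point of $V_j$, and sends the horizontal foliation to $\cP_{\mathbf F}$. It is given by lifting paths, so it depends continuously on $\mathbf F$.

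We define $\cQ_{\mathbf F}$ as the plug obtained from $\cP_{\mathbf F}$ by replacing it with $(\Theta_{j,\mathbf F})_*\mathcal L$ on each $V_j\times\clo$. It depends continuously on $\mathbf F$ in the $C^\infty$ topology. Moreover, it is joined to $\cP_{\mathbf F}$ by a path of smooth plugs: move $\omega$ linearly to $d\theta+v\,dx$, and then to $d\theta$. All these forms are nonsingular, since $U>0$ wherever $v=0$. They are integrable, since they only involve two variables.

\begin{lem}\label{l:relations}
Let $\mathbf F\in\tR^\infty(\Gamma)$, and let $\cG$ be a $C^2$ foliation of $D^3\times\clo$ sufficiently $C^2$ close to $\cQ_{\mathbf F}$. Then the holonomies of $\cG$ along $\ell_1,\dots,\ell_m$ are defined and form an element of $\tR^2(\Gamma)$.
\end{lem}

\begin{proof}
The foliation $\cG$ is transverse to the fibers over the compact manifold $Y':=Y\setminus\bigcup_j\mathrm{int}(V_j)$, which contains the loops $\ell_i$. Let $\rho:\pi_1(Y')\to\Diff^2_+(\clo)$ be the action on the circle induced by its holonomy.

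Let $c$ be a meridian or a longitude of the torus $\partial V_j$. Moving $c$ radially sweeps out an annulus $c\times[0,1]$ in $\{0\le x\le1\}$. The product of this annulus with the fiber is a copy of the manifold $N$ of \S\ref{s:mather}. It is transverse to $\mathcal L$, which induces $\cG_0$ on it. Therefore, $\Theta_{j,\mathbf F}^*\,\cG$ induces on $N$ a foliation that is $C^2$ close to $\cG_0$. By Proposition \ref{p:lock}, $\rho$ is trivial on the conjugacy class of $c$.

Applied to the meridians, this shows (by van Kampen's theorem) that $\rho$ factors through $\pi_1(Y)$. In this group, the longitude of $V_j$ is conjugate to $w_j(\ell_1,\dots,\ell_m)$. Hence $w_j(\rho(\ell_1),\dots,\rho(\ell_m))=\id$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:univ}]
Take $e$ and $\iota$ from Lemma \ref{l:insert} with $k=3$, and let $\fol(\mathbf F):=\iota(\cQ_{\mathbf F})$. This map is continuous, and the paths described above join each of its values to $\cF_0$.

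Each $\fol(\mathbf F)$ has an open neighborhood in $\Fol^2(M)$ consisting of foliations $\cF$ that are transverse to $e$ and for which Lemma \ref{l:relations} applies to $e^*\cF$. Let $\mathcal V$ be the union of these neighborhoods. For $\cF\in\mathcal V$, let $\hol(\cF)$ be the $m$-tuple of holonomies of $e^*\cF$ along $\ell_1,\dots,\ell_m$. This belongs to $\tR^2(\Gamma)$ and has the required continuity properties. Finally, $\cQ_{\mathbf F}$ coincides with $\cP_{\mathbf F}$ over the loops $\ell_i$, so $\hol(\fol(\mathbf F))=\mathbf F$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Failure of local connectedness: a proof of Theorem \ref{t:main}}
\label{s:main}

Let $\Gamma$, $\mathsf t$ and $\cX$ be given by Theorem \ref{t:group}. Let $\tilde\cX$ be the preimage of $\cX$ in $\tR^2(\Gamma)$, and let $\varrho:\tilde\cX\to\R/\Z$ be the rotation number of the image of $\mathsf t$. This function is continuous and takes only irrational values.

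\begin{lem}\label{l:cantor}
The space $Z:=\tilde\cX\cap\tR^\infty(\Gamma)$, endowed with the $C^\infty$ topology, contains a Cantor set $K_0$ on which $\varrho$ is injective.
\end{lem}

\begin{proof}
This is a standard argument. Being closed in $\tDiff^\infty_+(\clo)^m$, the space $Z$ is separable and admits a complete metric. By Theorem \ref{t:group}, $\varrho$ is injective on some uncountable subset $Z_0$. After removing countably many points, we may assume that $Z_0$ has no isolated point. We can then inductively choose closed balls $B_w\subset Z$, indexed by the finite words $w$ in $0$ and $1$, centered in $Z_0$ and of positive radius at most $2^{-|w|}$, such that $B_{w0}$ and $B_{w1}$ are contained in $B_w$ and have disjoint images under $\varrho$. The set $K_0:=\bigcap_k\bigcup_{|w|=k}B_w$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:univ} to $\Gamma$, and let
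$$K:=\fol(K_0),\qquad\cU:=\hol^{-1}(\tilde\cX).$$
Since $\fol$ is continuous and injective, $K$ is a Cantor set in the path component of $\cF_0$. The set $\cU$ is open in $\Fol^2(M)$ and contains $K$. The function $\varrho\circ\hol$ is continuous on $\cU$ and takes only irrational values, so it is constant on each connected component of $\cU$. It is also injective on $K$. Hence distinct points of $K$ lie in distinct components.

For $2\le r\le\infty$, every $C^r$ neighborhood of a point of $K$ contains uncountably many points of $K$. If such a neighborhood is contained in $\cU$, it therefore has uncountably many components.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bundle}]
Since $n-1\ge4$, there is a closed $(n-1)$-manifold $B$ with fundamental group $\Gamma$. For each Diophantine $\alpha$, suspend over $B$ an action given by Theorem \ref{t:group}(ii). This yields a minimal foliation transverse to the fibers of an oriented circle bundle. Such bundles are classified by the countable group $H^2(B;\Z)$, so uncountably many of these foliations live on the same one. On the space of $C^r$ foliations transverse to the fibers of this bundle, the holonomy is a continuous map to $\cR^2(\Gamma)$. By Theorem \ref{t:group}, it sends our foliations to pairwise distinct components.
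\end{proof}

\begin{rem}\label{r:dim3}
The hypothesis $n\ge4$ is essential at one point of our construction: the relators must be represented by disjoint embedded curves in $Y$. For $n=3$, the base $Y$ would be a surface, where this is in general impossible. We leave the corresponding case open.
\end{rem}

\begin{qsintro}
Is $\Fol^\infty(M)$ locally connected for every closed 3-manifold $M$?
\end{qsintro}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Commuting diffeomorphisms below class $C^2$: a proof of Theorem \ref{t:low}}
\label{s:low}

We start from commuting maps of the type built by Pixton \cite{pixton} and Tsuboi \cite{tsuboi}, and we make a semistable fixed point disappear. The time needed to cross the resulting passage will be a discrete invariant that tends to infinity. A similar passage appears in the discontinuity example of \cite[\S6]{EN}. The use of transit times to disprove local connectedness is familiar in holomorphic dynamics since the work of Lavaurs \cite{lavaurs}.

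\vspace{0.3cm}

\noindent{\bf {\em The building blocks.}} We use a well-known equivariant family due to Yoccoz. Let $\varphi(y):=\frac12+\frac1\pi\arctan(y)$ and, for $0<\ell\le1$, let $\varphi_\ell(y):=\ell\,\varphi(\ell y)$. This is a diffeomorphism from $\R$ to $(0,\ell)$. The map $\varphi$ sends $\partial_y$ and $y\,\partial_y$ to the smooth vector fields
$$X:=\frac{\sin^2(\pi x)}{\pi}\,\partial_x,\qquad Z:=-\frac{\sin(2\pi x)}{2\pi}\,\partial_x$$
on $[0,1]$. Denoting their flows by $X^s$ and $Z^s$, and letting $s:=\log(\ell'/\ell)$, we have
$$\varphi_{\ell'}\varphi_\ell^{-1}(x)=\ell'\,Z^s(x/\ell),\qquad\varphi_\ell\,T_{\pm1}\,\varphi_\ell^{-1}(x)=\ell\,X^{\pm\ell}(x/\ell).$$
Both maps extend smoothly to $[0,\ell]$, with derivative 1 at the endpoints. For $s$ in a bounded set, their derivatives are bounded away from zero, and
\begin{equation}\label{e:blocks}
\big|D^2(\varphi_{\ell'}\varphi_\ell^{-1})\big|\le C\,\frac{|s|}{\ell},\qquad\big|D^2(\varphi_\ell\,T_{\pm1}\,\varphi_\ell^{-1})\big|\le C.
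\end{equation}

Let $(I_i)_{i\in\Z}$ be consecutive intervals in $[0,1]$, ordered from left to right, whose lengths $\ell_i$ satisfy, for every $\tau\in(0,1)$,
\begin{equation}\label{e:lengths}
\big|\log(\ell_{i+1}/\ell_i)\big|\le C_\tau\,\ell_i^{\,\tau}.
\end{equation}
Let $\phi_i:\R\to\mathrm{int}(I_i)$ be the appropriate translate of $\varphi_{\ell_i}$. On $I_i$, define
$$F:=\phi_{i+1}\phi_i^{-1},\qquad g:=\phi_i\,T_{(-1)^i}\,\phi_i^{-1},$$
and extend both maps by the identity. Then $f:=F^2$ commutes with $g$. By \eqref{e:blocks} and \eqref{e:lengths}, the derivatives $DF$ and $Dg$ are $\tau$-H\"older on each $I_i$ with a uniform constant, and they equal 1 on $\partial I_i$. Hence $f$ and $g$ are $C^{1+\tau}$ diffeomorphisms. Their norms, and those of their inverses, are bounded in terms of $C_\tau$.

\vspace{0.3cm}

\noindent{\bf {\em A convergent sequence of commuting pairs.}} Let
$$\lambda_i:=\frac{c}{(|i|+2)\log^2(|i|+2)},$$
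with $c$ chosen so that $\sum_i\lambda_i=\frac14$. These numbers satisfy \eqref{e:lengths}. Let $(f_\infty,g_\infty)$ be the pair obtained by performing the construction twice with these lengths: once with intervals $I_i'$ filling $(\frac14,\frac12)$, and once with intervals $I_i''$ filling $(\frac12,\frac34)$.

For $k\ge1$, let $(f_k,g_k)$ be the pair obtained from a single family $(I_i^k)_i$ whose union has $\frac14$ as its left endpoint, with lengths
$$|I_i^k|:=\lambda_i\quad\mbox{for }i\le k,\qquad|I_i^k|:=\lambda_{i-2k}\quad\mbox{for }i\ge k.$$
These lengths satisfy \eqref{e:lengths} uniformly in $k$. For fixed $i$ and large $k$, we have $I_i^k=I_i'$, while $I^k_{2k+i}$ is a translate of $I_i''$ that converges to it. Hence $(f_k,g_k)$ converges pointwise to $(f_\infty,g_\infty)$ on a dense set. Being bounded in $C^{1+\tau}$ for all $\tau<1$, the sequence converges in $C^r$ for all $r<2$.

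\vspace{0.3cm}

\noindent{\bf {\em The crossing time.}} Let $x_0$ and $y_0$ be the midpoints of $I_0'$ and $I_1''$, respectively. The pair $(f_\infty,g_\infty)$ satisfies the open conditions
\begin{equation}\label{e:open}
f(x_0)>x_0,\qquad g(x_0)>x_0,\qquad g(y_0)<y_0.
\end{equation}
Consider the pairs $(f,g)$ of continuous, strictly increasing maps from $[\frac18,\frac78]$ to $\R$ such that $fg$ and $gf$ are defined and equal on $[x_0,y_0]$, with the uniform topology. Let $\mathcal O$ be the subset of those that satisfy \eqref{e:open}.

\begin{lem}\label{l:crossing}
For large $k$, no connected subset of $\mathcal O$ contains both $(f_k,g_k)$ and $(f_\infty,g_\infty)$.
\end{lem}

\begin{proof}
Let $(f,g)\in\mathcal O$. If $x\in[x_0,y_0]$ satisfies $g(x)>x$, then $g(f(x))=f(g(x))>f(x)$. By induction and \eqref{e:open}, the increasing sequence $f^j(x_0)$ never hits $y_0$. It follows that, for each $j\ge1$, the set
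$$\mathcal O_j:=\big\{(f,g)\in\mathcal O:\ f^{j-1}(x_0)<y_0<f^j(x_0)\big\}$$
is both open and closed in $\mathcal O$. For large $k$, the map $f_k$ has no fixed point in $[x_0,y_0]$, so $(f_k,g_k)$ belongs to some $\mathcal O_j$. The pair $(f_\infty,g_\infty)$ belongs to none of them, because $f_\infty$ fixes $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:low}]
For the interval, the statement follows at once from Lemma \ref{l:crossing}. For the circle, identify $0$ with $1$, and apply the lemma to the lifts of nearby commuting pairs that are close to $(f_\infty,g_\infty)$ on $[0,1]$. These lifts commute, since their commutator is an integer translation close to the identity.

For foliations, we first suspend. Let $\beta\ge0$ be a smooth compactly supported function on $\R^2$ whose integer translates sum to 1. For $1\le k\le\infty$ and $\vartheta\in\R^2$, let
$$H^k_\vartheta:=\sum_{(i,j)\in\Z^2}\beta\big(\vartheta-(i,j)\big)\,f_k^ig_k^j.$$
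This is a diffeomorphism of $[0,1]$, equal to the identity near the endpoints, and
$$H^k_{\vartheta+(1,0)}=H^k_\vartheta\circ f_k,\qquad H^k_{\vartheta+(0,1)}=H^k_\vartheta\circ g_k.$$
The graphs of the maps $\vartheta\mapsto H_\vartheta^k(x)$ thus define a foliation $\mathcal S_k$ of $\mathbb T^2\times[0,1]$ whose leaves near the boundary are the tori $x=\mathrm{const}$. In the coordinate given by $H_0^k$ on the fiber over $0$, its holonomies are $f_k$ and $g_k$. After composing the fiber coordinate with $(H_0^k)^{-1}$, that is, replacing $H^k_\vartheta$ by $H^k_\vartheta\circ(H_0^k)^{-1}$, the leaves are unchanged; to avoid this change of coordinates altogether, we choose $\beta$ so that $\beta(0)=1$, which gives $H^k_0=\id$. The plane field of $\mathcal S_k$ has equation $dx=(d_\vartheta H^k_\vartheta)\circ(H^k_\vartheta)^{-1}$. These plane fields are bounded in $C^{1+\tau}$ for each $\tau<1$ and converge uniformly, so $\mathcal S_k\to\mathcal S_\infty$ in $C^r$ for all $r<2$.

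Consider now the 2-plug defined by $u_0(x)\,d\theta+v_0(x)\,dx$, where $x$ is the radius on $D^2$ and $u_0,v_0$ are as in \S\ref{s:univ}. The region $\frac13\le x\le\frac23$ is a copy of $\mathbb T^2\times[0,1]$ foliated by tori. Replace the foliation there by $\mathcal S_k$. By Thurston's theorem, $M$ carries a smooth foliation, into which we insert the resulting plug using Lemma \ref{l:insert}. We obtain a sequence $\cF_k\to\cF_\infty$ in $\Fol^r(M)$.

Every foliation in a small enough neighborhood of $\cF_\infty$ induces on $\mathbb T^2\times[0,1]$ a foliation transverse to the second factor. Its two holonomy maps are defined on $[\frac18,\frac78]$, and they form an element of $\mathcal O$ that depends continuously on the foliation. By Lemma \ref{l:crossing}, for large $k$, no connected subset of this neighborhood contains both $\cF_k$ and $\cF_\infty$. Thus $\Fol^r(M)$ is not locally connected at $\cF_\infty$.
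\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
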